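\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\def\proof{\noindent\textbf{Proof. }}
\def\ep{\hfill$\Box$\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\noindent{\Large\textbf{Point vortices on the sphere: chaos of positive measure with opposite vorticities}}\\
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract.}
We consider four point vortices on the sphere, two of strength $+1$ and two of strength $-1$.
We prove that the initial conditions with a positive Lyapunov exponent form a set of positive Lebesgue measure.
More precisely, on suitable levels of low energy and small momentum, a single ergodic component of the reduced flow fills an arbitrarily large part of the level, and it has positive metric entropy.
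The equations of motion are the exact ones: no vortex is passive, and no perturbation or noise is added.\\

\noindent AMS classification scheme number: 76B47, 37D25, 37A25, 70H33

\section{Introduction}

Since Helmholtz \cite{H}, point vortices have been the simplest model of a two-dimensional ideal fluid.
The statistical theory of Onsager \cite{On49} supposes that a typical motion of the vortices explores its whole energy level.
This cannot hold for three vortices on the sphere \cite{KN98}, nor for four vortices with zero momentum \cite{Sa07}, since these systems are integrable.
For four vortices in general, numerical experiments have long shown large regions where nearby orbits separate exponentially \cite{NS78,AP82,EA88}.

The rigorous results do not account for these regions.
Non-integrability has been obtained from the splitting of separatrices \cite{Zi80,KC89,BB97}, but the resulting horseshoes have measure zero.
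The sets of positive measure provided by KAM theory \cite{Kh82} consist of regular motions.
To our knowledge, no system of point vortices on the sphere or in the plane has been proved to be chaotic on a set of positive measure.

Laurent-Polz \cite{LP02} studied $N$ vortices of strength $+1$ and $N$ of strength $-1$ on the sphere.
He found symmetric relative equilibria and determined the ranges, mostly narrow, in which they are stable.
Here we ask what the typical motion of his system is, and we give an answer for $N=2$, the first case which is not integrable.
At low energy the vortices form two tight dipoles, which run round the sphere in opposite directions.
We show that when the momentum is of order $\e^{3/2}$, where $\e$ is the size of the dipoles, nearly the whole level can be made one ergodic component with positive entropy (Theorem \ref{main}).
Onsager's hypothesis thus holds on these levels up to an arbitrarily small part of the measure.

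The difficulty is that an orbit may lose, in one encounter, the instability that it gained before.
For the standard map this is Sinai's problem.
Berger and Turaev \cite{BT19} obtained positive entropy after a smooth perturbation of the map.
The problem itself was solved recently, for large parameters, in \cite{OA26} (see also \cite{Sl26}).
That theorem concerns one explicit map, and makes no claim about the size of the chaotic set.

Section 3 gives a criterion for maps which are, on most of their domain, a fixed map followed by a strong twist.
It owes three ideas to \cite{OA26}: to measure the deficit from maximal growth, to show that long cancellations are rare by tests at matched scales, and to use a product estimate between past and future.
The proof of Proposition \ref{cancel} follows the scheme of that paper closely.
We combine these ingredients differently, through the times which are irregular in both directions.
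This replaces the limit objects of \cite{OA26} by one quadratic inequality, allows unbounded derivatives, and gives a component of nearly full measure.
No statement of \cite{OA26} is assumed.

Section 4 shows that the four vortices satisfy the criterion.
One encounter of the dipoles is described by an integrable planar problem.
A cycle of encounters gives the fixed map, and the slow precession between two cycles gives the twist.

\section{The system of four vortices on the sphere}

\subsection{Equations of motion}

The vortices $x_1,\dots,x_4\in S^2$ are distinct, with strengths $\lambda_1=\lambda_2=1$ and $\lambda_3=\lambda_4=-1$.
The equations and the Hamiltonian are
$$
\dot x_i=\sum_{j\ne i}\lambda_j\frac{x_j\times x_i}{1-x_i\cdot x_j},\qquad
H=\sum_{i<j}\lambda_i\lambda_j\ln|x_i-x_j|^2 .
$$
Define four vectors of $\R^3$ by
$$
x_1=u+v+w+n,\quad x_2=u-v-w+n,\quad x_3=u+v-w-n,\quad x_4=u-v+w-n .
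$$
Then $(u\pm n)\perp(v\pm w)$, $|u\pm n|^2+|v\pm w|^2=1$ and $u\cdot n=-v\cdot w$.
The distances between vortices of the same sign are $2|v\pm w|$.
The four others are $2|w\pm n|$ and $2|v\pm n|$.

\subsection{Symmetries}

The flow commutes with $SO(3)$.
It also commutes with the two relabellings $x_1\leftrightarrow x_2$ and $x_3\leftrightarrow x_4$, and with $(x_1,x_2,x_3,x_4)\mapsto-(x_3,x_4,x_1,x_2)$.
The last map is a product of two anti-symplectic symmetries, as in \cite{LP02}.
These three maps generate a group $\Gamma$ of eight symplectic transformations.

\subsection{Conserved quantities and main theorem}

The momentum is $\Phi=\sum\lambda_ix_i=4n$.
Given $B\ge2$ and a small $\e>0$, put $h=(2B\e/\pi)^{1/2}$ and
$$
\M(\e,B)=\{H=-\ln(16\e^4),\ |\Phi|=4h\e\}\,/\,(SO(3)\times\Gamma).
$$
This space has dimension three and carries the invariant Liouville measure $\mu$.
The energy condition reads
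\begin{equation}\label{energy}
\e^2\,|v+w|\,|v-w|=|w+n|\,|w-n|\,|v+n|\,|v-n| .
\end{equation}
We shall see that $\mu$ is finite and that almost every orbit is defined for all time.

\begin{theo}\label{main}
For every $\theta\in(0,\frac12)$ there is $B_0$ with the following property.
If $B\ge B_0$ and $0<\e<\e_0(B)$, the flow on $\M(\e,B)$ has an ergodic component of measure at least $(1-\theta)\mu(\M)$.
On this component, the largest Lyapunov exponent and the metric entropy are at least $c\sqrt{B/\e}\,\ln(1/\e)$, where $c>0$ is an absolute constant.
\end{theo}

By Fubini's theorem, the points of $(S^2)^4$ with a positive Lyapunov exponent therefore form a set of positive Lebesgue measure.

\section{A criterion for ergodicity}

This section does not involve the vortices, and its notation is independent.

\subsection{Statement}

Let $Y$ be a bounded open interval and $\Sigma=Y\times\R/\Z$, with coordinates $(y,\xi)$ and normalized area $\PP$.
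The direction $\partial_\xi$ is called \emph{horizontal}.
For large $K$, let $F=F_K$ be a diffeomorphism between two open subsets of full measure, preserving $d\xi\wedge dy$.
We write $z_i=F^iz$.

The \emph{cost} $a(z)$ is the least integer $a\ge1$ such that $F$ and $F^{-1}$ are defined on the discs of radius $K^{-a}$ about $z$ and $Fz$ respectively, with derivatives of order $k\le12$ bounded there by $K^{ka}$.
It follows from the definition that
\begin{equation}\label{robust}
|z-z'|\le K^{-2a(z)-1}\quad\Longrightarrow\quad|a(z)-a(z')|\le1 .
\end{equation}
We make four assumptions, which involve numbers $\gamma,\beta,\eta>0$.

\medskip
\noindent\textbf{(H1)} There are an open set $\G\subset\Sigma$ and an analytic area-preserving injection $S:\G\to\Sigma$ such that $F=T_K\circ S_K$ on each compact subset of $\G$ for large $K$.
Here $S_K\to S$ in $C^\infty$, $T_K(y,\xi)=(y,\xi+K\omega_K(y))$, $\omega_K\to\omega$ in $C^\infty$, and $\omega'\neq0$.
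The functions $y_\pm=y\circ S^{\pm1}$ satisfy $\partial_\xi y_\pm\ne0$.

\noindent\textbf{(H2)} The operator $\mathcal Pf(y)=\int1_\G(y,\xi)f(y_+(y,\xi))\,d\xi$ satisfies $\mathcal Pf\ge\gamma\int f\,d\PP$ for all $f\ge0$.

\noindent\textbf{(H3)} For some compact $G_0\subset\G$ and all large $K$, one has $\int_{\Sigma\setminus G_0}a\,d\PP\le\beta$.

\noindent\textbf{(H4)} Put $\varphi_\pm=\partial_yy_\pm/\partial_\xi y_\pm$.
Let $(y,\xi)\in\G$ and $(y',\xi')\in S\G$, with $\xi$ and $\xi'$ at distance at least $\eta$ from $\Z$, and let $\lambda\in\R\setminus\{0\}$.
Then none of the three functions
$$
\varphi_+(y,\xi+t),\qquad\varphi_-(y',\xi'+t),\qquad\varphi_+(y,\xi+t)-\lambda^{-2}\varphi_-(y',\xi'+\lambda t)
$$
has its eighth derivative identically zero near $t=0$.

\begin{theo}\label{crit}
There are absolute constants $\eta$ and $C$ with the following property.
Assume (H1)--(H4), put $\alpha=\sqrt{\beta/\gamma}$, and suppose $C\alpha<1/2$.
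Then for large $K$, the map $F$ has an ergodic component of probability at least $1-C\alpha$, on which the largest Lyapunov exponent and the entropy are at least $\frac14\ln K$.
\end{theo}

\noindent\textbf{Notation.}
The letter $C$ denotes absolute constants.
The symbols $O$ and $o$ refer to $K\to\infty$.
They may depend on the data above, but not on points or on time intervals.
We fix $\kappa=10^{-3}$, then a small absolute constant $\delta_1$, then a much smaller one $\delta$.

Choose compact sets with $G_0\subset{\rm int}\,G$, $G\subset{\rm int}\,G_1$ and $G_1\subset\G$.
Replacing $K$ by a constant multiple, we may assume $a=1$ on $G_1$.
The step from $i$ to $i+1$ is \emph{good} if $z_i\in G$, and \emph{bad} otherwise.
Put $c_i=0$ for a good step and $c_i=a(z_i)$ for a bad one, so that $\EE c_i\le\beta$.
For $s\le t$ let
$$
g(s,t)=\log_K\|DF^{t-s}(z_s)\|,\qquad W(s,t)=\sum_{s\le i<t}(1+2c_i),\qquad D=W-g .
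$$
A matrix of $SL_2(\R)$ and its inverse have the same norm.
Hence the \emph{deficit} $D$ satisfies, for $s\le x\le t$,
\begin{gather*}
D(s,t)\ge\sum_{s\le i<t}c_i,\qquad g(s,t)\ge t-s-D(s,t),\\
D(s,x)+D(x,t)\le D(s,t)\le D(s,x)+2W(x,t),
\end{gather*}
and likewise $D(s,t)\le2W(s,x)+D(x,t)$.
By (H1), good steps preserve a fixed horizontal cone and expand it by a factor of order $K$.
Thus $D(s,t)=o(1)(t-s)$ when all the steps are good.

A time $x$ (or the point $z_x$) is \emph{forward $\theta$-regular up to $N$} if $D(x,x+k)\le\theta k$ for $1\le k\le N$.
Backward regularity is defined in the same way.
Our aim is to bound $e_N=\EE D(0,N)/N$ uniformly in $N$.

\subsection{Contracted directions}

We use most contracted directions as in \cite{BC91}.
Call $z$ \emph{$k$-tame} if $z_0,z_1\in G_1$ and if $g(0,i)\ge0.99\,i$ and $\sum_{l<i}a(z_l)\le1.01\,i$ for $1\le i\le k$.
Then $a(z_l)\le1+0.01(l+1)$.
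Let $u^i$ be a unit vector most contracted by $DF^i(z)$.

\begin{prop}\label{tame}
At a $k$-tame point, for $1\le i\le k$:

\noindent(i) $u^1$ makes an angle $o(1)$ with $\ker dy_+$, and $|u^i\wedge u^k|=O(K^{-1.95i})$;

\noindent(ii) $|DF^iu^k|\le K^{-0.9i}$;

\noindent(iii) the derivative of the field $u^k$ is $O(1)$; the derivative of $\ln\|DF^i\|$ is $O(1)$ along $u^k$, and $O(K^{1.2i})$ in any direction.

\noindent The same holds for $F^{-1}$, with $\ker dy$ in place of $\ker dy_+$.
\end{prop}

\proof
The first assertion follows from (H1).
Since area is preserved,
$$|u^i\wedge u^{i+1}|\le K^{-g(0,i)}K^{a(z_i)-g(0,i+1)}\le K^{-1.95i},$$
and this is $O(K^{-2})$ for $i=1$.
We get (i) and (ii), and also $|DFu^k|=O(K^{-1})$.

For a unit vector $p$ put $\Omega_p=(DF^k)^{-1}\partial_pDF^k$.
If the index $l$ denotes the image under $DF^l$, then
\begin{equation}\label{omega}
q\wedge\Omega_pq'=\sum_{l<k}q_{l+1}\wedge D^2F(z_l)(p_l,q'_l).
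\end{equation}
Let $\sigma=\|DF^k\|$, $u=u^k$, and let $f$ be a unit vector orthogonal to $u$.
Differentiating the eigenvalues and eigenvectors of $(DF^k)^TDF^k$ gives
$$
|\partial_p\ln\sigma|=|u\wedge\Omega_pf|,\qquad|\partial_pu|\le2|u\wedge\Omega_pu|+2\sigma^{-4}|f\wedge\Omega_pf| .
$$
By (\ref{omega}), the first quantity is $O(K^{1.2k})$ and the last term is $O(K^{-3.96k+3.05k})$.
The same formulae hold with $i$ in place of $k$.
In the sums which remain to be estimated, $q$ and one of $p,q'$ are contracted as in (ii).
The term of index $l\ge2$ is then at most $K^{1.12-0.77l}$.
The terms $l=0,1$ are $O(1)$, because for a step in $G_1$
$$|D^2F^{\pm1}(p,q)|=O\big(K|p||q|+|DF^{\pm1}p|\,|DF^{\pm1}q|\big).\eqno\Box$$

The pair $(y,y_+)$ is a local coordinate system on $\G$.
Cover $G$ by finitely many \emph{squares} $R\subset{\rm int}\,G_1$ of a grid of small mesh $\varrho$ in these coordinates.
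The integral curves of $u^k$ are called \emph{$k$-leaves}.

\begin{prop}\label{leaf}
Let $z\in R$ be forward $\kappa$-regular up to $k\ge2$.
Its $k$-leaf is a graph $y_+=\Upsilon(y)$ over the side of $R$, with $\Upsilon'=o(1)$ and $\Upsilon''=O(1)$.
Every point $z'$ with $|y_+-\Upsilon(y)|\le10K^{-3k/2}$ is $k$-tame, and
\begin{equation}\label{close}
|z'_i-z_i|\le K^{-0.4i},\qquad|g(0,i)(z')-g(0,i)(z)|\le\kappa\qquad(1\le i\le k).
\end{equation}
\end{prop}

\proof
The inequalities (\ref{close}) imply that $z'$ is $k$-tame.
Indeed, a step which is good for $z$ has cost $1$ for $z'$.
A step $i$ which is bad for $z$ has cost at most $\kappa(i+1)$, so by (\ref{robust}) its cost changes by a factor at most $2$.

Now move from $z$ along the leaf, and then across it.
As long as the point is tame, Proposition \ref{tame} bounds the two quantities in (\ref{close}) by $O(K^{-0.9i}+K^{1.01i-1.5k})$ and $o(1)$.
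These bounds are stronger than (\ref{close}), so the result follows by continuity.
\ep

\subsection{Past and future}

A \emph{forward strip} of $R$ is the region between two graphs $y_+=\Upsilon(y)$ over the side of $R$, with $\Upsilon'=o(1)$ and $\Upsilon''=O(1)$, whose width varies by a factor $1+O(\varrho)$.
Backward strips are defined by exchanging $y$ and $y_+$.
A set has \emph{forward size at most $p$} if its part in each square is covered by finitely many forward strips of that square, and the probabilities of all these strips add up to at most $p$.
Backward size is defined likewise.

\begin{prop}\label{product}
Let $\varrho$ be small enough, $M\ge1$ fixed and $K$ large.
If $U^+$ has forward size at most $p^+$ and $U^-$ has backward size at most $p^-$, then
$$
\PP(z_0\in U^-,\ z_M\in U^+,\ z_0,\dots,z_M\in G)\le p^-\big(p^++(1-\gamma)^{M-1}\big)+\beta .
$$
\end{prop}

\proof
Call \emph{flat} a graph of $y$ over $\xi$ with slope $o(1)$ and curvature $O(1)$.
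Call it a \emph{turn} if $\xi$ runs over a full period.
A flat curve crossing $R$ meets each forward strip in the same proportion as the area does, up to a factor $1+O(\varrho)$.
Hence a turn at height $y$ meets $U^+\cap G$ in a length at most $f(y)+o(1)$, where $0\le f\le1$ and $\int f\,d\PP\le p^++O(\varrho)$.
There are finitely many squares, so $f$ can be chosen in an equicontinuous family.

By (H1), $F$ maps a flat curve in $G_1$ onto a succession of turns and two end pieces.
Each turn comes from an arc of length $O(1/K)$, with distortion $1+o(1)$, and lies at height $y_++o(1)$.
By induction on $i$, the points of a turn at height $y$ with $z_0,\dots,z_i\in G$ and $z_i\in U^+$ have length at most $\mathcal P^if(y)+o(1)$.

Now $\mathcal P1\le1$ and $\int\mathcal Pf\,d\PP\le\int f\,d\PP$.
So (H2) gives
$$\sup\mathcal P^if\le\gamma\int f\,d\PP+(1-\gamma)\sup\mathcal P^{i-1}f,\quad\mbox{and then}\quad\mathcal P^if\le\int f\,d\PP+(1-\gamma)^i.$$
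It remains to foliate the backward strips by flat curves, and to apply this bound with $i=M-1$ to their images.
\ep

\begin{prop}\label{twosided}
For fixed $M$, large $K$ and every $N$, the probability that time $0$ is neither forward nor backward $\delta$-regular up to $N$ is at most
$$CM\beta+C(e_N+\beta)\big(e_N+\beta+(1-\gamma)^{M-1}\big).$$
\end{prop}

\proof
Let $U^+$ be the set of points which, for some $k\in[1/\delta,N]$, are forward $\kappa$-regular up to $k$ and satisfy $D(0,k)>\delta k/2$.
Define $U^-$ in the same way for the past.

Outside an event of probability $CM\beta$, the steps $|i|\le4M/\delta$ are good, and $c_i\le\delta|i|/2$ for all $i$.
If time $0$ is then not forward $\delta$-regular, there is a first $k\le N$ with $D(M,M+k)>\delta k/2$.
It satisfies $k\ge3M/\delta$ and $D(M,M+k)\le\delta k/2+2+4\delta k\le\kappa k$.
Thus $z_M\in U^+$, and similarly $z_0\in U^-$.
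By Proposition \ref{product}, it suffices to bound the sizes of $U^\pm$ by $C(e_N+\beta)$.
We treat $U^+$.

To each $z\in U^+\cap R$ attach the strip of half-width $K^{-3k/2}$ about its $k$-leaf.
Select a maximal disjoint family of these strips, in order of increasing $k$.
A strip of order $k'$ meets a selected strip of order $k\le k'$.
Along its central leaf, $u^{k'}$ differs from $u^k$ by $O(K^{-1.95k})$.
By Proposition \ref{tame}(iii) and Gronwall's lemma, this leaf stays in the selected strip widened three times.
So the size of $U^+$ is at most $C$ times the probability of the union of the selected strips.

Let $\tilde D$ be $D$ plus four times the sum of the costs of the steps outside $G_0$.
By (\ref{robust}) and (\ref{close}), $\tilde D(0,k)\ge\delta k/4$ on a strip of order $k$.
The function $\tilde D$ is non-negative and superadditive, and $\EE\tilde D(0,N)\le N(e_N+4\beta)$.
It follows that
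$$\PP\big(\tilde D(0,k)\ge\delta k/4\mbox{ for some }k\le N\big)\le C(e_N+\beta).$$
Indeed, for $k>N/2$ this is Markov's inequality for $\tilde D(0,N)$.
For $k\le N/2$, cover the offending times of $[0,N/2]$ from left to right by disjoint intervals of this kind: their number is at most $4\tilde D(0,N)/\delta$.
\ep

\subsection{Long cancellations are rare}

Let $A_n$ be the event that $\sum_{-n\le i<n}c_i\le\delta_1n$ and that some unit vector $u$ satisfies both inequalities $|DF^{\pm n}u|\le K^{-(1-\delta_1)n}$.

\begin{prop}\label{cancel}
For large $K$ and all $n$, one has $\PP(A_n)\le C\min(2^{-n},n\beta)$.
\end{prop}

\proof
By the invariant cone, $A_n$ requires a bad step, which gives the second bound.
For the first one we may assume that $n$ exceeds an absolute constant.

\medskip\noindent\emph{Matched times.}
Choose $v\in\{\partial_y,\partial_\xi\}$ with $|u\wedge v|\ge1/2$.
Put $u_i=DF^iu$, $v_i=DF^iv$ and $\tau_i=\log_K|v_i|$.
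Area preservation gives $\tau_{\pm n}\ge(1-2\delta_1)n$.
For $0\le i<n$ let
$$
d_i=\big[1+2c_i-\tau_{i+1}+\tau_i\big]+\big[1+c_i+\log_K(|u_{i+1}|/|u_i|)\big].
$$
The first bracket is at least $c_i$, the second is non-negative, and $\sum d_i\le6\delta_1n$.
Call $j\in[1,n-1]$ \emph{clean} if $d_l+\dots+d_j\le\kappa(j-l)$ for all $0\le l<j$.
Covering from right to left shows that at most $12\delta_1n/\kappa$ times are not clean.
At a clean time the steps $j-1$ and $j$ are good, $|u_{j+1}|\le K^{\kappa-1}|u_j|$, and
\begin{equation}\label{clean}
|v_l|\le K^{-(1-\kappa)(j-l)}|v_j|,\qquad\sum_{l\le i<j}a(z_i)\le(1+\kappa)(j-l)\qquad(0\le l<j).
\end{equation}
Clean negative times are defined with $F^{-1}$.

For each clean $j\in[2,n/3]$, let $k$ be the first index with $\tau_{-k}\ge\tau_j$.
Discard $j$ if the step between $-k$ and $-k+1$ is bad, or if one of these two times is not clean.
The levels $\tau_j$ of clean times are spaced by at least $1-\kappa$, so at most $C\delta_1n/\kappa+C$ values are discarded, with $C$ independent of $\delta_1$.
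For the others, one of $\tau_{-k},\tau_{-k+1}$ is within $1/2$ of $\tau_j$.
Keeping every fourth value, we obtain $q=\lceil n/20\rceil$ pairs of clean times $(j,-k)$ with $|\tau_j-\tau_{-k}|\le1/2$.
Both indices increase from one pair to the next, and $\tau_j$ increases by at least $3.9$.

To such a pair we attach the points $x_+=z_j$ and $x_-=T_K^{-1}z_{-k+1}=S_Kz_{-k}$.
Let $L_\pm$ be the lengths of the images of $v$ at these points.
Their ratio is $O(K^{1/2})$ in either order.
The pair has \emph{type $+$} if $\xi(x_+)$ is within $\eta$ of $\Z$.
If not, it has \emph{type $-$} when $\xi(x_-)$ is within $\eta$ of $\Z$, and \emph{type $0$} otherwise.
Its \emph{radius} $r$ is $1/L_\pm$ for the types $\pm$, and $\varrho/\max L_\pm$ for the type $0$.

Fix the vector $v$, the pairs and their types.
There are at most $2\cdot4^n3^q$ choices.
Fix also a line in the direction $v$, and let $E$ be the set of its points in $A_n$ which admit these choices.
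We claim that for each $z\in E$ and each of the $q$ pairs,
\begin{equation}\label{porous}
\mbox{the $r/K$-neighbourhood of $E\cap[z-rv,z+rv]$ has length at most $7\eta r$.}
\end{equation}

\noindent\emph{The image of the line.}
Consider the forward side, and rescale $v$ so that $L_+=1$.
Write $z_l(t)=F^l(z+tv)=z_l+tv_l+w_l(t)$.
For $d\ge1$ put $R_d=K^{0.9d}$.
Let $\|\cdot\|_d$ be the $C^9$ norm in the variable $t/R_d\in[-1,1]$, which is an algebra norm up to a constant.
We show by induction on $l\le j-d$ that
\begin{equation}\label{lin}
\|w_l\|_d\le K^{-0.05}R_d|v_l| .
\end{equation}
Assume this for $i<l$.
Then $\|z_i(\cdot)-z_i\|_d\le K^{-a(z_i)}$ by (\ref{clean}), and the Taylor remainder of $F$ at step $i$ has norm at most $CK^{2a(z_i)}R_d^2|v_i|^2$.
Transporting these remainders to time $l$ gives
$$
\|w_l\|_d\le CR_d^2\sum_{i<l}K^{1-(j-l)-(1-4\kappa)(j-i)}\le CR_d^2K^{4\kappa-(2-4\kappa)(j-l)} .
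$$
Since $|v_l|\ge K^{-(1+\kappa)(j-l)}$, this proves (\ref{lin}).

The last map applied is $T_KS_K$ on the forward side and $T_K^{-1}$ on the backward side.
Both have all their derivatives $O(K)$ on a disc of fixed radius.
So (\ref{lin}) with $d=1$ shows that the derivative of the final curve $x_\pm(t)$ is $C^8$-close to a constant on the scale $R_1$.
In particular $x_\pm(t)$, $|t|\le1$, is $o(1)$-close in $C^9$ to a horizontal segment described with unit speed.
This proves (\ref{porous}) for the types $\pm$.

Along a curve $z(t)$, let $\nu$ be the normal vector with $z'\wedge\nu=1$.
The \emph{slope} of the line spanned by $\nu+sz'$ is the number $s$.
The map $DF$, from $z_l(t)$ to $z_{l+1}(t)$, adds to every slope the number
$$\sigma_l(t)=\langle DF\nu_l,z_{l+1}'\rangle/|z'_{l+1}|^2 .$$
For $d=j-l\ge2$, (\ref{lin}) bounds the $C^8$ norm of $\sigma_l$ on the scale $R_{d-1}$ by $K^{2.1d}$.
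Hence $|\sigma_l^{(8)}|\le K^{2.1d-7.2(d-1)}$.
For the last map the bound is $K^{2.1-7.2}$.
Thus the total change of slope $\sigma_\pm(t)$ between $z+tv$ and $x_\pm(t)$ satisfies $\sigma_\pm^{(8)}=o(1)$ for $|t|\le1$.

\medskip\noindent\emph{Pairs of type $0$.}
Let $-\tilde\varphi_\pm(t)$ be the slope, along $x_\pm(t)$, of the kernel of $d(\xi\circ T_K^{\pm1}S_K^{\pm1})$.
By (H1), for $|t|\le\varrho$ the function $\tilde\varphi_\pm$ is $o(1)$-close in $C^8$ to the restriction of $\varphi_\pm$ to the horizontal segment.
This differential has size of order $K$.
At a point of $E$ we have $|u_{j+1}|\le K^{\kappa-1}|u_j|$, and similarly in the past.
So the image of its vector $u$ makes an angle $O(K^{-1.9})$ with the kernel.

Now use the common parameter $z+tv/\max L_\pm$, and put $\lambda_\pm=L_\pm/\max L_\pm$.
Then $\lambda_\pm^{-2}=O(K)$.
Computing the initial slope of $u$ from each side, we find that the function
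$$
Q(t)=\lambda_+^{-2}(\sigma_++\tilde\varphi_+)(\lambda_+t)-\lambda_-^{-2}(\sigma_-+\tilde\varphi_-)(\lambda_-t)
$$
is $O(K^{-0.9})$ at all points of $E$ with $|t|\le\varrho$.

Suppose that (\ref{porous}) fails along a sequence $K\to\infty$.
Along a subsequence, $x_\pm$ and $\lambda_\pm$ converge, and $Q^{(8)}$ converges uniformly to an analytic function.
One of $\lambda_\pm$ equals $1$, so by (H4) this limit is not zero.
Away from its finitely many zeros, $|Q^{(8)}|$ is bounded below.
On an interval where this holds, divided differences show that $\{|Q|\le K^{-1/2}\}$ cannot contain nine points at mutual distances $K^{-1/20}$ or more.
The $1/K$-neighbourhood of this set therefore has length tending to $0$.
This contradiction proves (\ref{porous}).

\medskip\noindent\emph{Covering.}
Let $r_1(z),\dots,r_q(z)$ be the radii of $z\in E$.
They satisfy $r_{i+1}\le r_i/K$.
Let $V_i$ be the union of the intervals of radius $r_i(z)/3$ about the points $z\in E$.
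By Vitali's lemma we may select disjoint intervals such that each interval of the family meets a selected one of at least half its radius.
Applying (\ref{porous}) at the selected centres gives $|V_{i+1}|\le11\eta|V_i|$.
Integrating over the lines, we obtain
$$\PP(A_n)\le C\,4^n3^q(11\eta)^{q-1}.$$
We fix the absolute constant $\eta$ so that this is at most $C2^{-n}$.
\ep

\subsection{Proof of Theorem \ref{crit}}

\noindent\textbf{The quadratic inequality.}
Fix $N\ge2$, and let $p_N$ be the probability that time $0$ fails to be $\kappa$-regular up to $N$ in at least one direction.
At a time $x$ which is $\kappa$-regular in both directions, the contracted directions of the past and of the future are uniformly transverse, by Proposition \ref{tame}(i).
Hence $D(s,t)\le D(s,x)+D(x,t)+o(1)$ when $s\le x\le t$ and $t-s\le N$.
Cutting $[0,N]$ at all such times gives
\begin{equation}\label{ep}
e_N\le2p_N+2\beta+o(1).
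\end{equation}

Let $\chi_i=1$ if time $i$ is $\delta$-regular up to $N$ in neither direction, and $\chi_i=0$ otherwise.
Put
$$X_i=c_i+\chi_i+\sum_nn1_{A_n}(z_i).$$
We claim that if $\ell=t-s\le N$ and $D(s,t)>\kappa\ell$, then $X_s+\dots+X_t\ge\delta\ell$.
Such an interval contains a bad step, so we may assume $\ell\ge1/\delta$.
We may also assume that the sums of the $c_i$ and of the $\chi_i$ are less than $\delta\ell$.

Let $x$ be the first forward $\delta$-regular time of $[s,t]$, or $t$ if there is none.
Let $x'$ be the last backward $\delta$-regular time of $[s,x]$, or $s$ if there is none.
All the times strictly between $x'$ and $x$ have $\chi_i=1$.
So $W(x',x)\le4\delta\ell$ and
$$D(s,x)+D(x,t)\le10\delta\ell .$$
With $n=\lceil\kappa\ell/8\rceil$, it follows that $g(s,x)+g(x,t)-g(s,t)\ge4n$.
In particular both $x-s$ and $t-x$ are at least $n$.
Let $u^-$ and $u^+$ be the unit vectors at $z_x$ most contracted by $DF^{s-x}$ and $DF^{t-x}$.
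Since $K^{g(s,t)}\ge K^{g(s,x)+g(x,t)}|u^+\wedge u^-|$, their angle is $O(K^{-4n})$.
Moreover
$$|DF^nu^+|\le K^{W(x+n,t)-g(x,t)}\le K^{10\delta\ell-n},$$
and likewise for $DF^{-n}u^-$.
As $\delta$ is much smaller than $\kappa\delta_1$, we get $z_x\in A_n$, and the claim follows.

The maximal ergodic inequality now gives $p_N\le C\,\EE X_0$.
By Propositions \ref{twosided} and \ref{cancel},
\begin{equation}\label{pe}
p_N\le C\Big[M\beta+\sqrt\beta+(e_N+\beta)\big(e_N+\beta+(1-\gamma)^{M-1}\big)\Big].
\end{equation}
Take for $M$ a large absolute multiple of $1/\gamma$.
Then (\ref{ep}) and (\ref{pe}) give, for large $K$ and all $N\ge2$,
$$e_N\le C\alpha+Ce_N^2 .$$
Thus either $e_N\le2C\alpha$ or $e_N\ge1/(2C)$.
On the other hand $e_N\le(N+2)\beta+o(1)$ and $e_{N+1}\le e_N+3/N$.
If $\alpha$ is smaller than an absolute constant, the sequence $e_N$ starts below the gap and cannot jump over it.
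So $e_N$ and $p_N$ are at most $C\alpha$ for all $N$.
The set $\mathcal R$ of points which are $\kappa$-regular in both directions for all time has probability at least $1-C\alpha$.
On $\mathcal R$ the Lyapunov exponent is at least $(1-\kappa)\ln K$.

\medskip\noindent\textbf{Ergodicity.}
We use Hopf's argument.
Let $E$ be an invariant set.
Up to a null set, $E$ is defined by the forward Birkhoff averages of countably many continuous functions.
So we may assume that it contains every point which is forward asymptotic to one of its points.

Let $A\subset E\cap\mathcal R\cap R$ be compact.
By Propositions \ref{tame} and \ref{leaf}, $A$ is covered by a finite disjoint union $A^k$ of forward strips, made of $k$-leaves whose points satisfy (\ref{close}) for some $z\in A$.
By compactness, a point lying in infinitely many $A^k$ is forward asymptotic to a point of $A$, so it belongs to $E$.
By Fatou's lemma, $\limsup_k\PP(A^k)\le\PP(E\cap R)+o(1)$.
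Hence the compact subsets of $E\cap\mathcal R$ have forward size at most $\PP(E)+o(1)$.
The same argument applies in the past.

Proposition \ref{product}, with $M=1+\lceil1/(\alpha\gamma)\rceil$, now gives $\PP(E)\le\PP(E)^2+C\alpha$.
So every invariant set has probability within $C\alpha$ of $0$ or of $1$.
The algebra of invariant sets therefore has an atom $\mathcal C$ with $\PP(\mathcal C)\ge1-C\alpha$.

\medskip\noindent\textbf{Entropy.}
We follow Ma\~n\'e \cite{Ma81}.
Let $r$ be the return time to $\mathcal R\cap\mathcal C$ and $W=W(0,r)$, which is integrable by Kac's formula.
Partition $\mathcal R\cap\mathcal C$ according to the values of $r$ and $W$, and then by a grid of mesh $K^{-10W}$.
This partition has finite entropy.

By Proposition \ref{tame}(i), applied at both ends, $DF^r$ maps a fixed horizontal cone into a cone of angle $o(1)$ and expands it by at least $K^{0.9}$.
On the disc of radius $K^{-3W}$ about $z$, one has $|D^2F^r|\le K^{3W}$.
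Hence nearly horizontal chords of an element of the partition remain nearly horizontal, and are expanded by at least $K^{1/2}$.
A cylinder of length $n+1$ thus meets each horizontal circle in a set of diameter at most $K^{-n/2}$.
The return map has entropy at least $\frac12\ln K$, and Abramov's formula ends the proof.
\ep

\section{The motion of two dipoles}

We return to the vortices.
The constants in $O(\cdot)$ are now absolute, and those in $O_B(\cdot)$ may depend on $B$.
We always take $\e$ small in terms of $B$.
Note that $\e\le h^2$.
The letter $R$ denotes a large absolute constant.

\subsection{Separated dipoles}

Assume $|v|\ge|w|$, which can be arranged by a relabelling.
If $|v|\ge2R\e$, then (\ref{energy}) shows that $\rho=|w|$ is close to $\e$.
The vortices then form the dipoles $(x_1,x_3)$ and $(x_2,x_4)$, with centres $q_\pm=u\pm v$.

Choose a direct orthonormal frame with $e_3=w/\rho$, in which $q_\pm$ have longitudes $\pm s$.
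Let $m\in S^2$ be the vector $n/|n|$ written in this frame, and $\nu=n/\rho$.
The relations $q_\pm\perp w\pm n$ give
\begin{equation}\label{chart}
q_\pm=\rho_\pm\Big(\cos s,\ \pm\sin s,\ \mp\frac{\nu_1\cos s\pm\nu_2\sin s}{1\pm\nu_3}\Big),
\end{equation}
where $\rho_\pm>0$ is fixed by $|q_\pm|^2=1-|w\pm n|^2$.
Thus $(s,m)$ are coordinates on this part of $\M$.
Because of $\Gamma$, the angle $s$ is taken modulo $\pi$, and $m$ modulo the change of sign of any two components.
Put
$$d=(\sin^2s+h^2|m_1|^2)^{1/2},$$
which is about half the distance between the dipoles.

\begin{prop}\label{outer}
For $d\ge R\e$ one has $\e\dot s=1+O(h^2+\e^2/d^2)$ and
$$
\frac{dm}{ds}=(hm_3e_3+\mathcal E)\times m,\qquad
\mathcal E=\Big(O\Big(\frac{\e^2}{d^3}\Big),\ O\Big(\frac{\e^2}{d^2}\Big),\ O\Big(h^2+\frac{\e^2}{d^2}\Big)\Big).
$$
With a suitable normalization, $d\mu=\e(1+O(h+\e^2/d^2))\,ds\,dm$.
All these functions are holomorphic in $m\in\C^3$, with the same bounds, when $|m|\le2$, $h|{\rm Im}\,m_1|\le d/4$ and $d\ge R\e/2$.
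\end{prop}

\proof
We work directly in the complex domain, with the bilinear scalar product.
For $\rho/\e$ near $1$, (\ref{chart}) gives $q_\pm=(\cos s,\pm\sin s,\mp\nu_1\cos s)+O(hd)$, so $|v\cdot v|$ is comparable to $d^2$.
The implicit function theorem applied to (\ref{energy}) gives $\rho=\e(1+O(h^2+\e^2/d^2))$.

The kernel $2x'\times x/(x-x')^2$ is holomorphic and $O(1/d)$ when $x$ and $x'$ lie in balls of radius $cd$ about $q_+$ and $q_-$.
Its first component is $O(1)$, since both points are within $O(d)$ of the axis of $e_1$.
The velocity induced by one dipole on the other is a first difference of this kernel, and $\dot w$ is a mixed second difference.
Cauchy's estimates give
$$
\dot q_\pm=\pm\frac{(w\pm n)\times q_\pm}{(w\pm n)^2}+O\Big(\frac\e{d^2}\Big),\qquad
\dot w=O\Big(\frac{\e^2}{d^3}\Big),\qquad e_1\cdot\dot w=O\Big(\frac{\e^2}{d^2}\Big).
$$
So the angular velocity $\Omega$ of the frame has $\Omega_1=O(\e/d^3)$ and $\Omega_2=O(\e/d^2)$.
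The third components of $q_\pm$ are $O(\min(d,h))$.
Computing the rate of change of their longitudes, we get
$$\pm\dot s+\Omega_3=\big(\pm1-\nu_3+O(h^2)\big)/\rho+O(\e/d^2).$$
The equations follow, since $\dot m=-\Omega\times m$.

For two unit vectors with sum or difference $p$, the product of the area elements is a constant times $d^3p\,d\phi/|p|$, where $\phi$ is the angle of rotation about $p$.
Applying this to the two dipoles, the volume of $(S^2)^4$ is a constant times $(1+O(\nu))\,d\rho\,ds\,d^3n$ times the Haar measure of the frame.
Finally $\partial_\rho H=-4\e^{-1}(1+O(h^2+\e^2/d^2))$.
\ep

\subsection{Close encounters}

\begin{prop}\label{inner}
Let $l$ be the smallest distance between two vortices, and let $\mathcal N$ be the part of $\M$ where $|v|,|w|\le4R\e$.
Then $\int_{\mathcal N}l^{-2}d\mu=O(\e/h)$.
\end{prop}

\proof
Take as coordinates $r_\pm=|v\pm w|$ and the angles $\phi_\pm$ of $v\pm w$ about $u\pm n$.
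The formula for the area elements, applied now to the pairs of the same sign, shows that $d\mu$ is comparable to
$$|n|^{-1}\,\delta\big(H+\ln(16\e^4)\big)\,r_+r_-\,dr_+dr_-d\phi_+d\phi_- .$$
The differences between vortices of opposite signs are $2n\pm(v+w)\pm(v-w)$.
Let $\Delta$ be the smallest of their lengths.
Since $4u\cdot n=r_-^2-r_+^2$, the field $r_+\partial_{r_+}$ moves $u$ at the rate $O(r_+^2/|n|)$.
It therefore moves these differences at the rate $\pm(v+w)+o(r_+)$.
The same holds for $r_-$.

If $r=\min r_\pm\le\Delta/100$, then $l=2r$ and $r\partial_rH\ge1$.
Otherwise assume, by symmetry, that $\Delta=2|w+n|$.
Then $|v\mp n|\le51r_\pm$, and (\ref{energy}) gives $|w+n||w-n|\ge\e^2/51^2$.
So all the distances are comparable to $\e$, and $(r_+\partial_{r_+}+r_-\partial_{r_-})H=-4+o(1)$.

In both cases one of the two variables satisfies $r=O(l)$ and $|r\partial_rH|\ge1$.
The level is algebraic of bounded degree, so the integral of $l^{-2}\delta(\cdots)\,r\,dr$ in this variable is $O(1)$.
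The other variables contribute $O(\e^2)$, and $|n|=h\e$.
\ep

It follows that $\mu(\M)=\pi^2\e(1+o(1))$ and that $l^{-2}$ is integrable.
The derivative of the vector field and $d\ln l/dt$ are both $O(l^{-2})$.
So almost every orbit is defined for all time and has Lyapunov exponents.

A \emph{lap} is the motion between two successive passages through the section $s=\pi/2$ modulo $\pi$.
Let $L$ be the corresponding symplectic map.
Near $m_1=0$ we use the coordinates
$$b=hm_1/\e,\qquad(m_2,m_3)=\sqrt{1-m_1^2}\,(-\cos\psi,\sin\psi),$$
with $\psi$ modulo $\pi$ and $(b,\psi)$ identified with $(-b,-\psi)$.
The flux of $\mu$ through the section is $(1+O(h))\,dm$.
We call \emph{area} this flux multiplied by $2/(\pi h)$.
It tends to $db\,d\psi/B$.

\begin{prop}\label{lap}
Let $b_*=b+\frac B2\sin2\psi$ be the \emph{impact parameter}.
As $\e\to0$, the map $L$ converges in $C^\infty$, on compact subsets of $\{b_*\ne0,\pm1\}$, to
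$$L_0:\quad\psi'=\psi+\Theta(b_*),\qquad b'=b_*+\tfrac B2\sin2\psi'.$$
The function $\Theta$ is odd and analytic, does not depend on $B$, and is unbounded on each side of $1$.
For large $b>0$ it has a convergent expansion
$$\Theta(b)=\frac{3\pi}{4b^4}\big(1+O(b^{-2})\big).$$
\end{prop}

\proof
For bounded $b$ and $d\ge R\e$, Proposition \ref{outer} gives
\begin{equation}\label{bpsi}
\frac{db}{ds}=\frac B\pi\sin2\psi+O_B\Big(h+\frac{h\e}{d^2}\Big),\qquad\frac{d\psi}{ds}=O_B\Big(h^2+\frac{\e^2}{d^3}\Big).
\end{equation}
These equations hold also for small imaginary parts of $b$ and $\psi$.
So $b$ reaches the value $b_*+o(1)$ at the encounter.
The part $|s|\ge R'\e$ of the lap changes $\psi$ by $O_B(R'^{-2})+o(1)$.

During the rest of the lap, rescale lengths about $e_1$ by $\e$ and time by $\e^2$.
The equations converge analytically to the planar ones, and $n/\e\to0$.
In the limit the vortices form a parallelogram $\pm(v+w)$, $\pm(v-w)$, with $v,w\in\C$.
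This is a classical integrable case (see \cite{EA88}):
$$
\dot v=-i\,\overline{\Big(\frac{v^2}{w(v^2-w^2)}\Big)},\quad
\dot w=i\,\overline{\Big(\frac{w^2}{v(v^2-w^2)}\Big)},\quad
|v^2-w^2|=|vw|^2,\quad v\cdot w=-b_* .
$$
The change $\Theta$ of $\psi$ is the angle through which the axis of the dipoles turns.

Put $v/w=e^{r+i\phi}$, and write $b$ for $b_*$.
After a positive change of time,
$$
\dot v=-ie^{r-2i\phi}\sinh(r+i\phi)\,v,\qquad\dot w=ie^{-r+2i\phi}\sinh(r+i\phi)\,w,
$$
and the two integrals give
$$4\cos^2\phi\,\sinh^2r=b^2-\sin^22\phi .$$
The only equilibria of $(r,\phi)$ are at $r=0$, $\cos2\phi=0$, where $|b|=1$.
For $b>1$, the orbit which comes from $r=+\infty$ returns there, while $\phi$ runs from $\pi/2$ to $3\pi/2$.
Along it
$$\frac{d\arg w}{d\phi}=\frac{\sinh^2r+2\sin^2\phi}{2\sinh r\cosh r}-\frac12,$$
so that
$$
\Theta(b)=\int_0^{\pi/2}\bigg(\frac{b^2+\sin^22\phi}{\sqrt{(b^2-\sin^22\phi)(b^2+4\cos^4\phi)}}-1\bigg)d\phi .
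$$
With $P=\sin^22\phi$ and $Q=4\cos^4\phi$, the coefficients of $b^{-2}$ and $b^{-4}$ in the integrand are $(3P-Q)/2$ and $(7P^2-6PQ+3Q^2)/8$.
Their mean values are $0$ and $3/2$.

For $0<b<1$ the orbit goes on to $r=-\infty$: the dipoles exchange their partners.
Then $\Theta$ is, up to a constant, the integral of the same fraction over the part of $(\pi/4,\pi/2)$ where $\sin2\phi<b$.
Both integrals diverge as $b\to1$.

We have obtained pointwise convergence of $L$.
The maps $L$ are holomorphic and bounded on a fixed complex neighbourhood of each point, so the convergence holds with all derivatives and the limit is analytic.
\ep

Consider an orbit of $L_0$ with impact parameters $b_k$.
It satisfies
\begin{equation}\label{rec}
\psi_{k+1}=\psi_k+\Theta(b_k),\qquad b_{k+1}=b_k+B\sin2\psi_{k+1}.
\end{equation}
Suppose that it comes from infinity with non-zero speed.
Using the symmetry, we may assume that it comes from $-\infty$.
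Since $\Theta=O(b^{-4})$, there are $\psi_-\in(0,\pi/2)$ and $\xi$ such that, as $k\to-\infty$,
$$\psi_k\to\psi_-,\qquad b_k=V(k+\xi)+o(1),\qquad V=B\sin2\psi_- .$$
The \emph{incoming coordinates} of the $k$-th point are $y=\sin^2\psi_-$ and $\tau=k+\xi$.
They are analytic, and the area is $d\tau\,dy$.
\emph{Outgoing coordinates} are defined in the same way for $k\to+\infty$, with a limit angle $\psi_+$.
The \emph{scattering map} $S$ sends the incoming pair $(y,\xi\bmod1)$ to the outgoing one.
We put
$$\psi_*=B^{-3/4},\qquad Y=(\sin^2\psi_*,\cos^2\psi_*),\qquad K=1/h .$$

\subsection{Precession between the encounters}

Put $\vartheta=h/|m_1|$.
When $\vartheta$ is smaller than an absolute constant, Proposition \ref{outer} applies during the whole lap, and $L$ is given by
\begin{equation}\label{far}
\begin{gathered}
m_1'=m_1-\pi hm_2m_3+O(h^2+h\vartheta^2),\\
m_2'=m_2+\pi hm_1m_3+O(\vartheta^2),\qquad m_3'=m_3+O(\vartheta^2).
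\end{gathered}
\end{equation}
These formulae hold for complex $m$ with $|m|\le3/2$ and $|{\rm Im}\,m_1|\le|m_1|/8$.

Write $(m_1,m_2)=\sqrt{1-m_3^2}\,(\sin\chi,-\cos\chi)$, with $m_3>0$ and $0<\chi<\pi$.
Fix an open interval $Y'$ with $\overline Y\subset Y'$ and $\overline{Y'}\subset(0,1)$, and a large number $R_1=R_1(B)$.
For $m_3^2$ near $\overline{Y'}$, (\ref{far}) gives
\begin{equation}\label{chi}
\chi'=\chi+\pi hm_3+O_B(h\vartheta).
\end{equation}
So an orbit which leaves the zone $|m_1|\le R_1h$ near $\chi=0$ comes back to it near $\chi=\pi$.
Meanwhile $m_3$ changes by $O_B(1/R_1)$.
We call this piece of orbit a \emph{flight}.

\begin{prop}\label{flight}
On the flights there are functions $y$, $\tau_{\rm out}$ and $\tau_{\rm in}$, with $y$ covering $Y'$, such that:

\noindent$\bullet$ $y\circ L=y$; for each of the two functions $\tau$, one has $\tau\circ L=\tau+1$ and the area is $d\tau\,dy$;

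\noindent$\bullet$ as $\e\to0$, $(y,\tau_{\rm out})$ at the beginning of the flights and $(y,\tau_{\rm in})$ at their end converge in $C^\infty$, as functions of $(b,\psi)$, to the outgoing and incoming coordinates;

\noindent$\bullet$ $\tau_{\rm in}-\tau_{\rm out}=K\omega_K(y)$, where $\omega_K\to-y^{-1/2}$ in $C^\infty$.
\end{prop}

\proof
In the middle zone $\pi/8<\chi<7\pi/8$, the map $L$ is $O_B(h^2)$-close in $C^\infty$ to the time $h$ map of $\pi m_3\partial_\chi$.
So its iterates of order $O(1/h)$ converge there in $C^\infty$ to the flow of this field.
Let $f(\chi)$ be a smooth function of integral $1$, supported in $(\pi/4,3\pi/4)$.
The sum along the flight
$$\tilde y=h\sum_k\big(\pi m_3^3f(\chi)\big)\circ L^k$$
is exactly invariant.
It is a Riemann sum, and converges to $m_3^2$ in $C^\infty$ in the middle zone.
Its Hamiltonian field is $\pi hm_3\partial_\chi+o(h)$ there, and commutes with $L$.
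Hence $L$ is the time $T(\tilde y)$ map of this field, with $T\to1$ in $C^\infty$.
Let $y$ be a primitive of $T(\tilde y)\,d\tilde y$ which tends to $\tilde y$.
Then $L$ is the time one map of the Hamiltonian field of $y$.

Take a point $(b,\psi)$ at the beginning of a flight, and an integer $k$, with $hk$ convergent, such that $L^k$ brings it near $\chi=\pi/2$.
For initial values in a small fixed complex neighbourhood, the increments (\ref{chi}) have a small argument.
So the orbit stays in the domain of (\ref{far}), and $L^k$ is holomorphic and bounded on this neighbourhood.
The change of $m_3$ in the $j$-th lap is $O_B(j^{-2})$.
By Proposition \ref{lap} and dominated convergence,
$$m_3\circ L^k\to\sin\psi_+,\qquad\chi\circ L^k-\pi hk\sin\psi_+\to0,$$
and this holds with all derivatives.
Thus $y=y\circ L^k$ tends to $\sin^2\psi_+$.
The end of the flights is treated with $L^{-1}$.

At each end, fix a level curve of the limit coordinate $\tau$.
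Define $\tau_{\rm out}$ and $\tau_{\rm in}$ as the time along the Hamiltonian flow of $y$, with the limit value on these curves.
The first two properties follow.

The difference $\tau_{\rm out}-\tau_{\rm in}$ is, up to a constant, the travel time from one curve to the other.
For $y$ near $y_0$, take $k=\lfloor1/(2h\sqrt{y_0})\rfloor$.
The images of the two curves under $L^k$ and $L^{-k}$ converge in $C^\infty$ to $\chi=\frac\pi2\sqrt{y/y_0}$ and $\chi=\pi-\frac\pi2\sqrt{y/y_0}$.
So $h$ times the travel time tends to
$$\frac1{\sqrt{y_0}}+\frac{1-\sqrt{y/y_0}}{\sqrt y}=\frac1{\sqrt y}.\eqno\Box$$

We identify $\Sigma=Y\times\R/\Z$ with the set of flights with $y\in Y$, by means of $\xi=\tau_{\rm in}\bmod1$.
Let $F$ send each of them to the next such flight of the same orbit.
This map preserves area, and it is defined almost everywhere by Poincar\'e recurrence.

Let $\G$ be the open set of $(y,\xi)\in\Sigma$ whose $L_0$-orbit avoids $b_k=0,\pm1$ and escapes with $y_+\in Y$ and $\partial_\xi y_+\ne0$.
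Since $S$ preserves area, $\partial_\xi y_-\ne0$ on $S\G$.
Propositions \ref{lap} and \ref{flight} show that (H1) holds.

\subsection{The scattering map}

In this subsection, limits refer to $B\to\infty$.

\begin{prop}\label{scat}
For large $B$, (H4) holds, and (H2) holds with $\gamma=c/B$.
Moreover $\PP(\Sigma\setminus\G)=o(1/B)$, and the points with $|b_*|\le2R$ which lie on no orbit of $\G$ have area $o(1/B)$.
\end{prop}

\proof
For $y\in Y$ the speed $V$ is at least $B^{1/4}$.
Number the orbit so that $b_0$ is the first impact parameter with $b_0\ge-V/2$.
The earlier kicks $\Theta(b_k)$ add up to $O(1/B)$, which is much less than $\psi_*$.
So they change the speed by $O(1)$ only, and $\partial_\xi b_0=V(1+o(1))$.

Suppose that $\psi_1$ is at distance at least $\psi_*/2$ from $\frac\pi2\Z$.
The new speed is then at least $B^{1/4}/2$ in absolute value.
Either it differs from $V$ by less than a tenth, or $|\Theta(b_0)|\ge c\psi_*$.
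In the second case $|b_0|=O(B^{3/16})=o(B^{1/4})$.
In both cases (\ref{rec}) shows that the orbit escapes, with $\psi_+=\psi_1+O(1/B)$ up to the symmetry.
For $k\ge1$, $|b_{\pm k}|$ is comparable to $k|b_{\pm1}|$, and $|b_{\pm1}|\ge cB^{1/4}$.
Hence
$$\sigma:=\sum_{k\ne0}|\Theta'(b_k)|=O(B^{-5/4}),\qquad\sum_{k\ne0}k^2|\Theta'(b_k)|=O(\sigma).$$

\noindent\emph{Transversality.}
Differentiating (\ref{rec}) gives
$$\partial_\xi b_k=V+\sum_{i<k}t_{ik}\Theta'(b_i)\,\partial_\xi b_i,\qquad|t_{ik}|\le2B(1+|i|)(1+|k|).$$
Iterate this relation.
The index $0$ occurs at most once in each product, so
\begin{equation}\label{trans}
V^{-1}\partial_\xi\psi_+=\sum_k\Theta'(b_k)+O(B\sigma)\big(|\Theta'(b_0)|+\sigma\big).
\end{equation}
If $|b_0|\ge R$, all the terms of the sum are negative, and (\ref{trans}) is not zero.
If $|b_0|\le R$, it is not zero as soon as $|\Theta'(b_0)|\ge CB^{-5/4}$.
The function $\Theta$ is analytic and non-constant on each of its intervals, so this excludes a set of $b_0$ of length $o(1)$.

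We count the other exceptional orbits with the invariant measure $db\,d\psi$, for which $\Sigma$ has measure about $B$.
For these orbits, $\psi_0$ or $\psi_1$ is within $2\psi_*$ of $\frac\pi2\Z$.
Those with $|b_0|\le B^{1/4}$ have measure $O(B^{1/4}\psi_*)$.
For the others the kick is $O(1/B)$, so $\psi_-$ is within $3\psi_*$ of $\frac\pi2\Z$, and they have measure $O(B\psi_*^2)$.
Both bounds are $O(B^{-1/2})$.
Conversely, let $|b_*|\le2R$, and let the angles before and after the kick be at distance at least $2\psi_*$ from $\frac\pi2\Z$.
The same estimates, in both directions of time, put this point on an orbit with $y,y_+\in Y$.
This proves the last two assertions.

\medskip\noindent\emph{Assumption (H2).}
Fix a compact interval of $(1,\infty)$ on which $\Theta$ varies by $2\pi$.
For any $y\in Y$, let $\xi$ vary so that $b_0$ crosses this interval.
Then $\psi_1$ crosses $[0.6\psi_*,\frac\pi2-0.6\psi_*]$ modulo $\pi$, so $y_+$ covers $Y$.
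By (\ref{trans}), $\partial_\xi y_+=O(B)$ there.
The change of variables formula gives $\mathcal Pf\ge(c/B)\int f\,d\PP$.

\medskip\noindent\emph{Assumption (H4).}
Let $\xi$ lie in a small complex neighbourhood of $[\eta,1-\eta]$, and let $\psi_-$ vary in a complex disc of radius $cV/B$.
All the kicks are then $O(V^{-4})$, and (\ref{rec}) gives $b_k=V(k+\xi)(1+o(1))$, uniformly in $k$ and in $y\in Y$.
Therefore
$$\psi_+-\psi_-=\frac{3\pi}{4V^4}\big(\zeta(4,\xi)-\zeta(4,1-\xi)+o(1)\big),$$
where $\zeta(p,\xi)=\sum_{k\ge0}(k+\xi)^{-p}$.
The same formula holds in the outgoing coordinates.
By Cauchy's estimate, the derivative of this difference in $\psi_-$ is $O(BV^{-5})=o(1)$.
It follows that
$$\varphi_\pm=\mp A_\pm(y)\,Z_\pm,\qquad A_\pm>0,\qquad Z_\pm\to Z(\xi):=\frac1{\zeta(5,\xi)+\zeta(5,1-\xi)},$$
where the convergence is uniform in $y$ and holds with all $\xi$-derivatives.

The function $Z$ is meromorphic in $\C$.
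In every sector $|\arg x|\le\theta<\pi$, the Euler--Maclaurin formula gives the asymptotic series
$$\zeta(5,\tfrac12+x)\sim\sum_{j\ge0}B_{2j}(\tfrac12)\frac{(2j+3)!}{24\,(2j)!}\,x^{-4-2j},$$
where $B_{2j}$ are the Bernoulli polynomials.
This series is even and divergent.
So its reciprocal is even and is not a polynomial.
Hence $Z^{(8)}(\xi)$ is equivalent to $c_0\xi^{-2p}$ as ${\rm Im}\,\xi\to\pm\infty$ in a vertical strip, for some $c_0\ne0$ and some integer $p>0$.
In particular $Z$ is not a polynomial, which settles the first two functions of (H4).
Moreover, no identity
\begin{equation}\label{noid}
Z^{(8)}(\xi+t)=-A\,Z^{(8)}(\xi'+\lambda t),\qquad A>0,\quad\lambda\in\R\setminus\{0\},
\end{equation}
can hold, since $t\to i\infty$ would give $1=-A\lambda^{-2p}$.

Suppose that the third function violates (H4) along a sequence $B\to\infty$.
Then, for some $A>0$ and $\lambda\ne0$ depending on $B$,
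$$Z_+^{(q)}(\xi)=-A\lambda^{q-8}Z_-^{(q)}(\xi')\qquad\mbox{for all }q\ge8 .$$
We may assume that $\xi$ and $\xi'$ converge and, exchanging the two sides if necessary, that $|\lambda|\le1$.
At the limit points, choose $q\ge8$ with $Z^{(q)}(\xi')\ne0$, and then $q'>q$ with $Z^{(q')}(\xi)\ne0$.
Then $A|\lambda|^{q-8}$ is bounded above and $A|\lambda|^{q'-8}$ is bounded below.
So $A$ and $|\lambda|$ stay away from $0$ and $\infty$, and in the limit we obtain (\ref{noid}).
This is impossible.
\ep

\subsection{The exceptional orbits}

It remains to bound the cost of the orbits outside $\G$.
They may be captured for a long time, and we need no description of their motion.

\begin{prop}\label{cost}
Assumption (H3) holds with a number $\beta=\beta(B)$ such that $B\beta\to0$ as $B\to\infty$.
\end{prop}

\proof
Choose a compact $G_0\subset\G$ with $\PP(\G\setminus{\rm int}\,G_0)\le B^{-2}$.
Near a point $z\in\Sigma$, the map $F$ is a composition of $N$ laps, from the end of one flight to the end of the next, and of two charts with bounded derivatives.
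Call a lap \emph{close} if it leaves the region $d\ge R\e$.
Along this piece of orbit, we denote by:

\noindent - $N_1$ the number of close laps;

\noindent - $N_2$ the number of laps which start in $|m_1|\le R_1h$;

\noindent - $I$ the integral of $l^{-2}$ over the time spent in $\mathcal N$;

\noindent - $J$ the sum of $|\ln{\rm dist}(y,\partial Y)|$ over the flights with $y\in Y'$, including the first and the last.

Different points $z$ give disjoint pieces of orbit, and the flux of $\Sigma$ is comparable to $h$.
So the mean of a sum along these pieces is at most $C/h$ times the corresponding integral over the section, or over $\M$.
This gives $\EE N=O(K)$ and, with Proposition \ref{inner}, $\EE(N_2+I+J)=O_B(1)$.
A close lap has $|b_*|\le2R$.
Propositions \ref{lap} and \ref{scat} therefore give
\begin{equation}\label{n1}
\limsup_{\e\to0}\int_{\Sigma\setminus G_0}(1+N_1)\,d\PP=o(1/B).
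\end{equation}

We now bound the derivative of each lap.
In a close lap, (\ref{bpsi}) shows that the orbit stays in $\mathcal N$ from $s=-2R\e$ until it leaves through $s=2R\e$.
If $I'$ is its contribution to $I$, then $l\ge c\e e^{-CI'}$ during the lap.
By Gronwall's lemma, the lap map is holomorphic and bounded on a disc of radius $K^{-C}e^{-CI'}$.
Every other lap is holomorphic and bounded on a disc of radius $K^{-2}$.
If it starts in $|m_1|\le R_1h$, its derivative in the coordinates $(b,\psi)$ is $O_B(1)$, again by (\ref{bpsi}) and Gronwall's lemma.

For the remaining laps we use the norm
$$\frac{|\delta m_1|}{\max(|m_1|,h)}+\frac{|(\delta m_2,\delta m_3)|}{\psi_*},$$
which is equivalent to that of $(b,\psi)$ in the zone $|m_1|\le R_1h$.
By (\ref{far}) and Cauchy's estimates, the logarithm of the norm of $DL$ is at most
\begin{equation}\label{rate}
C\vartheta\,(\psi_*+|m_2m_3|)+O_B(h+\vartheta^2).
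\end{equation}
A lap with $|m_2m_3|>3\psi_*$ belongs to a flight with $y\in Y$, hence to the last flight.
Near the two ends of that flight, the first term of (\ref{rate}) is at most $C$ times the relative change of $m_1$.
So the sum of (\ref{rate}) over that flight is at most $C\ln K+O_B(1)$.
Let $\Psi$ be the sum of (\ref{rate}) over the laps with $|m_1|>R_1h$ and $|m_2m_3|\le3\psi_*$.
Integrating over this part of the section gives
$$\EE\Psi\le C\psi_*^2\ln K+O_B(1).$$

Define $\Lambda$ by
$$\ln\Lambda=C(1+N_1)\ln K+\Psi+C_B(1+N_2+I+J+N/K),$$
with large constants $C$ and $C_B$.
Then $N\le\Lambda$, and every product of consecutive derivatives of the laps has norm at most $\Lambda$.
Each lap has derivatives of order $k\le14$ at most $\Lambda^k$ on a disc of radius $1/\Lambda$.

Consider a disc of radius $\Lambda^{-8}$ about $z$, with the $C^{12}$ norm in the rescaled variable.
Transport the Taylor remainders as in (\ref{lin}).
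By induction, the non-linear part of each partial composition has norm at most $CN\Lambda^3(2\Lambda^{-7})^2\le\Lambda^{-7}$.
Because of the term $J$, no flight crosses $\partial Y$ on this disc, so the composition is $F$ there.
The same argument applies to $F^{-1}$.
Hence $a(z)\le C\log_K\Lambda$.
Integrating over $\Sigma\setminus G_0$ and using (\ref{n1}), we obtain
$$\limsup_{\e\to0}\int_{\Sigma\setminus G_0}a\,d\PP\le o(1/B)+CB^{-3/2}.\eqno\Box$$

\subsection{Proof of Theorem \ref{main}}

By Propositions \ref{scat} and \ref{cost}, the four assumptions hold for large $B$, and $\beta/\gamma\to0$ as $B\to\infty$.
For fixed large $B$ and small $\e$, Theorem \ref{crit} gives an ergodic component $\mathcal C$ of $F$, with $\PP(\mathcal C)$ as close to $1$ as we wish.
The orbits through $\mathcal C$ form an ergodic component of the flow.

The flux on $\Sigma$ is $\frac{\pi h}2dy\,d\xi$.
A flight consists of $Ky^{-1/2}(1+o(1))$ laps, each of duration $\pi\e(1+o(1))$.
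So the flights of $\mathcal C$ alone occupy the fraction
$$\int_{\mathcal C}\frac{dy\,d\xi}{2\sqrt y}+o(1)$$
of $\mu(\M)=\pi^2\e(1+o(1))$.
This exceeds $1-\theta$ for large $B$ and small $\e$.

The mean return time to $\mathcal C$ is $O(\e/h)$.
The Lyapunov exponent of the flow, and by Abramov's formula its entropy, are at least those of $F$ divided by this mean time.
They are therefore at least $c(h/\e)\ln(1/h)$, which is the stated bound.
\ep

\subsection{Conclusion}

Four vortices with non-zero momentum form the smallest system on the sphere which can be chaotic.
With opposite vorticities it is chaotic on a set of positive measure, and it can be ergodic on nearly all of a level.
The same system has the Lyapunov stable relative equilibria of \cite{LP02}, so stable and chaotic regimes both occur in it.

The proof gives no numerical values for $B_0$ and $\e_0$.
It says nothing about the small remaining part of the level, where KAM tori are to be expected.
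It also uses in an essential way that the reduced system has two degrees of freedom, and the corresponding question for $2N\ge6$ vortices is left open.

\end{document}
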